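\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\za}{z_{\rm anc}}
\newcommand{\zb}{z_{\rm bead}}

\begin{document}

\title{Crystallization in finite-range particle mixtures in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $d\geq 3$ there is a gas in $\R^d$, made of finitely many species of particles with translation-invariant pair interactions of finite range, that crystallizes. It has a Gibbs measure whose group of translation symmetries is exactly $\Z^d$ and whose density is periodic and not constant. The interactions may be taken to be hard constraints alone. This appears to be the first proof that a finite-range pair interaction in Euclidean space can produce a crystal at positive temperature. Our interactions are not rotation invariant.

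The construction resembles a device of Galvin, Kahn, Randall and Sorkin, in which a translation, protected by a moat and followed by a recoloring, does the work of a spin flip. Here a similar operation gives the gas an exact hidden continuous symmetry, which can be broken only together with translation invariance.

In the plane the same construction gives positional correlations that decay more slowly, on average, than any prescribed power of the distance.
\end{abstract}

\section{Introduction} \label{sec-intro}

A {\em mixture} in $\R^d$ consists of a finite set ${\cal S}$ of {\em species}, an {\em activity} $z_s>0$ for each species, and a bounded measurable function $g_{ss'}:\R^d\to[0,\infty)$ for each pair of species, with $g_{ss'}(x)=g_{s's}(-x)$. A {\em configuration} is a locally finite subset $X$ of $\R^d\times{\cal S}$, and a finite configuration has {\em weight}
\begin{equation} \label{eq-weight}
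\prod_{(y,s)\in X} z_s \prod_{\{(y,s),(y',s')\}\subseteq X} g_{ss'}(y-y').
\end{equation}
In physical terms $g_{ss'}$ is the Boltzmann factor of a translation-invariant pair potential at a fixed positive temperature. The mixture has {\em finite range} if each $g_{ss'}$ equals $1$ outside a bounded set. It is {\em hard-core} if each $g_{ss'}$ takes only the values $0$ and $1$. A pair of particles with factor $0$ is {\em forbidden}, and a configuration with no forbidden pair is {\em admissible}.

Equilibrium in infinite volume is described by {\em Gibbs measures}. These are the probability measures on admissible configurations with the following property for every bounded Borel set $D$. Given the particles outside $D$, the law of the particles inside $D$ has a density, with respect to the unit Poisson process on $D\times{\cal S}$, proportional to the product of those factors in (\ref{eq-weight}) that involve a particle of $D$. In all of our mixtures, adding a particle multiplies the weight by a bounded factor, so there is no difficulty with stability.

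The {\em crystal problem} asks whether such a system, which has no preferred positions, can have a Gibbs measure that is periodic without being translation invariant; see \cite{BlancLewin,Radin} for its history. At zero temperature there are positive answers for suitable potentials \cite{FlatleyTheil,Theil}. At positive temperature much less is known. The one-dimensional jellium is periodic \cite{Kunz}, but its potential grows with distance. Israel \cite{Israel} obtained broken translation invariance from a convexity argument, for interactions of infinite range that are not explicit. The order proved for elastic solids with dislocations \cite{BCHMR,GiulianiTheil} concerns models built on a reference lattice.

Other kinds of phase transition are known in the continuum. The first was found by Ruelle \cite{Ruelle}, for a hard-core mixture of two species. Later examples involve demixing \cite{GeorgiiHaggstrom}, condensation \cite{DereudreRenaudChan,LMP} and orientational order \cite{DGJ}. Recent additions are a singularity of the free energy for a radial potential with algebraic decay \cite{OpenAI} and a transition for hard disks in the hyperbolic plane \cite{BMP}. As far as we know, no finite-range pair interaction in Euclidean space, with any number of species, has been shown to have a crystalline Gibbs measure.

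Our first main result provides one.

\begin{thm} \label{thm-crystal}
For each $d\geq 3$ there is a finite-range mixture in $\R^d$ that has a Gibbs measure $\mu$ with the following properties.
\begin{enumerate}
\item[(a)] The measure $\mu$ is invariant under translation by $\Z^d$, and is mutually singular with its translate by any $x\notin\Z^d$.
\item[(b)] The particle density $\varrho$ of $\mu$, with all species counted, is $\Z^d$-periodic and satisfies
$$
\int_{[0,1)^d}\varrho(y)\,e^{2\pi i y_k}\,dy>0 \qquad (k=1,\ldots,d).
$$
\end{enumerate}
\end{thm}

A linear change of coordinates replaces $\Z^d$ by any other lattice. The potentials are explicit, and the theorem holds throughout an unbounded range of activities.

In the plane, translation invariance cannot be broken by any of a wide class of short-range potentials, including hard cores and mixtures \cite{FrohlichPfister,Mermin,Richthammer}. A planar solid is instead expected to have slowly decaying positional correlations, as in the harmonic approximation \cite{Jancovici}. To measure these, for bounded $D$ set
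$$
F_k(D)=\sum_{(y,s)\in X,\ y\in D}e^{2\pi i y_k}.
$$
If the truncated pair correlation is integrable, then the variance of $F_k(D)$ is at most a constant times the volume of $D$.

\begin{thm} \label{thm-plane}
For each $\eta\in(0,2)$ there is a finite-range mixture in $\R^2$ that has a translation-invariant Gibbs measure under which
$$
{\rm Var}\,F_1([0,m)^2)\geq c\,m^{4-\eta}
$$
for some $c>0$ and all large integers $m$.
\end{thm}

As in the models of \cite{GKRS} and \cite{Ruelle}, the order can be produced by entropy alone.

\begin{thm} \label{thm-hard}
Theorems \ref{thm-crystal} and \ref{thm-plane} hold with hard-core mixtures of finite range, provided that $\varrho$ and $F_1$ count only the particles of a suitable subset of the species.
\end{thm}

These are existence theorems, and the examples are designed for the proof. The number of species is very large. The potentials oscillate with the period of the crystal, and only a small fraction of its sites are occupied. The argument also depends on an exact cancellation, and we do not show that the conclusion survives a general perturbation. In particular, the following classical form of the problem remains open.

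\begin{conj}
There is a stable, radial pair potential of finite range for a single species in $\R^3$ that has a periodic Gibbs measure with non-constant density.
\end{conj}

The construction has a parallel in the work of Galvin, Kahn, Randall and Sorkin \cite{GKRS} on proper $3$-colorings of $\Z^d$, which builds on \cite{GalvinKahn}. The ordered phases of that model differ by a translation, so no permutation of the colors converts one into the other. Those authors translate the interior of a cutset by one step and recolor it. A moat along the cutset guarantees that the result is again a proper coloring. We build moats into the interaction, so that certain particles can be translated through a whole period without meeting a constraint, and we let a recoloring absorb the effect on all the other particles. This turns position modulo $\Z^d$ into a genuine spin.

The spins form a diluted plane rotator (XY) model, which we handle with known tools: the inequalities of Ginibre \cite{Ginibre} and Wells \cite{Wells}, and the ordering theorems of \cite{FSS,FrohlichSpencer}. Fluids of particles that carry rotators as internal spins were compared with lattice models by Gruber, Tamura and Zagrebnov \cite{GTZ}. Our treatment of the dilution follows Dario and Garban \cite{DarioGarban}.

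\medskip

Section \ref{sec-crystal} defines the mixture and proves Theorem \ref{thm-crystal}, assuming two lemmas; an outline of the argument is in Section \ref{sec-preview}. Theorem \ref{thm-plane} is derived in Section \ref{sec-plane}. The two lemmas are proved in Section \ref{sec-lemmas}, and Theorem \ref{thm-hard} in Section \ref{sec-hard}.

\section{Proof of Theorem \ref{thm-crystal}} \label{sec-crystal}

Apart from the deduction of Theorem \ref{thm-crystal} in Section \ref{sec-finitize}, everything in this section is valid for all $d\geq 2$.

\subsection{Some notation}

Distances are measured in the maximum norm $|\cdot|$, and $[n]=\{1,\ldots,n\}$. Set
$$
N=36^d,\qquad r=32dN,\qquad T=\{r,\,8r,\,17r\}.
$$
A cube of side $36r$ is covered by $N$ closed cubes of side $r$. Hence
\begin{equation} \label{eq-count}
\begin{array}{c}
\mbox{a set whose points are pairwise more than $r$ apart}\\
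\mbox{has at most $N$ points within distance $18r$ of any given point.}
\end{array}
\end{equation}

The {\em XY model} on a finite graph with couplings $J_{uv}\geq 0$ is the law of angles $\theta_u\in\R/2\pi\Z$ with density proportional to $\exp\{\sum_{uv}J_{uv}\cos(\theta_u-\theta_v)\}$. We write $\langle\cdot\rangle$ for its expectation. Ginibre \cite{Ginibre} proved that for any finite list of pairs $uv$, with repetitions allowed, and any choice of signs,
\begin{equation} \label{eq-ginibre}
\int\!\!\int\prod\big(\cos(\theta_u-\theta_v)\pm\cos(\theta'_u-\theta'_v)\big)\,d\theta\,d\theta'\geq 0.
\end{equation}
He deduced that $\langle\cos(\theta_u-\theta_v)\rangle$ is nonnegative and is nondecreasing in each coupling. We refer to this as {\em monotonicity}.

A parameter $\beta>0$ will be chosen later. Let $\tau_L(a,b)=\langle\cos(\theta_a-\theta_b)\rangle$ for the XY model on the discrete torus $\Z_L^d$ with all nearest-neighbor couplings equal to $\beta/4$. For $m\leq L$ set
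$$
K_L(m)=\sum_{a,b\in\{0,\ldots,m-1\}^d}\tau_L(a,b).
$$

\subsection{The mixture} \label{sec-mixture}

Define two positive $1$-periodic functions by
$$
w_+(\xi)=\exp\{\beta(\cos 2\pi\xi-1)\},\qquad w_-(\xi)=2-w_+(\xi).
$$
Fix constants $\kappa>0$ and $\Gamma\geq 1$, and even measurable functions $h_{k,\eps}:\R^d\to[1/\Gamma,\Gamma]$, for $k\in[d]$ and $\eps=\pm$, satisfying
\begin{equation} \label{eq-h}
h_{k,\eps}(x)=\left\{\begin{array}{ll}
\kappa\, w_\eps(x_k) & \mbox{if $|x|\leq 8r-1/2$,}\\
1 & \mbox{if $|x|\geq 8r+1/2$.}
\end{array}\right.
\end{equation}
Any such choice will do, for example $\kappa=1$ with $h_{k,\eps}=1$ in the remaining range. The freedom is used in Section \ref{sec-hard}.

One species consists of {\em anchors}, and has activity $\za$. The others consist of {\em beads}. A bead has a {\em type} $t\in[N]$ and a {\em color} $\sigma\in\{\pm\}^{[N]\times[d]}$. Each pair $(t,\sigma)$ is a species, with activity $\zb$. The color with all entries $+$ is {\em white}. Two particles at displacement $x$ are forbidden in the following cases.
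\begin{enumerate}
\item[(R1)] They are anchors, and $|x|\leq r$ or ${\rm dist}(|x|,T)\leq 2$.
\item[(R2)] They are an anchor and a bead, and $|x|\leq r$ or ${\rm dist}(|x|,T)\leq 1$. As an exception, the pair is allowed if the bead is white and $|x|<1/2$.
\item[(R3)] They are beads, and either $|x|\leq r$, or they have the same type and $|x|\leq 17r$.
\end{enumerate}
An allowed pair of beads $(t,\sigma)$, $(t',\sigma')$ with $t\neq t'$ has the Boltzmann factor
\begin{equation} \label{eq-beadfactor}
\prod_{k=1}^d h_{k,\eps_k}(x),\qquad \eps_k=\sigma(t',k)\,\sigma'(t,k).
\end{equation}
Every other allowed pair has factor $1$. The range is at most $17r+2$.

By (\ref{eq-count}), adding a bead without violating the rules multiplies the product of the factors (\ref{eq-beadfactor}) by a number between $1/\Gamma_1$ and $\Gamma_1$, where $\Gamma_1=\Gamma^{dN}$.

\subsection{Finitizing Theorem \ref{thm-crystal}} \label{sec-finitize}

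For $L\geq 20$, let $\mu_L$ be the law on configurations in the torus $\R^d/4rL\Z^d$ whose density is proportional to (\ref{eq-weight}). The side of the torus is an integer, so $e^{2\pi i y_k}$ is well defined on it. Set $D_m=[0,4rm)^d$, and write $\|\cdot\|$ for the $L^2$ norm.

\begin{thm} \label{thm-finite}
Fix $d\geq 2$ and $\beta>0$. If $\zb$ is sufficiently large, and $\za$ is sufficiently large in terms of $\zb$, then under $\mu_L$, for all $m\leq L$,
\begin{eqnarray}
\|F_1(D_m)\| & \geq & (K_L(m)/4)^{1/2}-Cm^{d-1}, \label{eq-one}\\
\Big\|\prod_{k=1}^dF_k(D_m)\Big\| & \geq & (K_L(m)/4)^{d/2}-Cm^{d^2-1}, \label{eq-all}
\end{eqnarray}
where $C$ depends only on $d$.
\end{thm}

We first show how this gives Theorem \ref{thm-crystal}. Adding a particle multiplies the weight by at most a constant. So for bounded $D$, the law under $\mu_L$ of the restriction $X_D$ has density at most $C_D^{1+|X_D|}$ with respect to the Poisson process, uniformly in $L$. This bound is integrable. Along a subsequence of even values of $L$, the measures $\mu_L$ therefore converge on all bounded local observables to a measure $\mu_\infty$. The limit is translation invariant, and it is a Gibbs measure because the range is finite.

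Now let $d\geq 3$. Fr\"ohlich, Simon and Spencer \cite{FSS} proved that if $\beta$ is large enough, then $K_L(L)\geq L^{2d}/2$ for all large even $L$. Fix such a $\beta$. The quantity $K_L(m)$ is the squared $L^2$ norm of the sum of $e^{i\theta_a}$ over a cube of side $m$. Averaging over the translates of that cube and using the triangle inequality gives $K_L(m)\geq m^{2d}/2$. Thus under $\mu_\infty$,
\begin{equation} \label{eq-limit}
\Big\|\prod_{k=1}^dF_k(D_m)\Big\|\geq 8^{-d/2}m^{d^2}-Cm^{d^2-1}.
\end{equation}

The number of particles in a unit cube is bounded. By the ergodic theorem for the action of $\Z^d$, the bounded limits
$$
\psi_k=\lim_{m\to\infty}F_k(D_m)/{\rm vol}(D_m)
$$
exist almost surely. They are unchanged when the configuration is altered in a bounded set, and
\begin{equation} \label{eq-equivariant}
\psi_k(X+x)=e^{2\pi i x_k}\psi_k(X)\qquad(x\in\R^d).
\end{equation}
By (\ref{eq-limit}) the event $\{\psi_1\cdots\psi_d\neq 0\}$ has positive probability. It is a translation-invariant tail event, so conditioning on it gives another translation-invariant Gibbs measure $\mu'$.

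Under $\mu'$, define $\Theta\in[0,1)^d$ by $\psi_k=|\psi_k|e^{2\pi i\Theta_k}$, and let $\mu$ be the law of $X-\Theta$. Since $\Theta$ is tail measurable, almost every conditional law of $\mu'$ given $\Theta$ is a Gibbs measure. Translates and mixtures of Gibbs measures are Gibbs measures, so $\mu$ is one too. It is $\Z^d$-invariant, because $\mu'$ and $\Theta$ are.

Under $\mu$ each $\psi_k$ is almost surely real and positive. With (\ref{eq-equivariant}), this proves (a). Finally, periodicity and bounded convergence give
$$
\int_{[0,1)^d}\varrho(y)e^{2\pi i y_k}\,dy=\E_\mu F_k([0,1)^d)=\E_\mu\psi_k>0,
$$
which is (b).

\subsection{Preview} \label{sec-preview}

Call the open unit cube centered at an anchor its {\em well}. A bead in a well is {\em bound}, and any other bead is {\em free}. A well is a fundamental domain for $\Z^d$, up to a null set. If a bound bead could move through its well feeling only periodic forces, then its position modulo $\Z^d$ would be a $d$-tuple of rotators. The function $w_+$ would couple these ferromagnetically.

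There are two obstacles. First, a finite-range interaction has edges, at which it is not periodic. The forbidden shells in (R1) and (R2) are moats that keep bound beads away from these edges.

Second, a pair potential cannot forbid free beads, and a free bead interacts with bound beads just as a bound one does. Its position would act on the rotators as a random field. The colors remove this effect. A bead carries separate signs for each type that it might meet, it meets each type at most once, and $w_++w_-$ is constant. So a free bead, summed over its colors, exerts no force on a bound one. A bound bead must be white, and escapes the cancellation.

The outcome is an analog of the surgery in \cite{GKRS}. Choose any set of bound beads, shift them by a common vector modulo $\Z^d$ within their wells, and recolor the free beads in all possible ways. The result is always admissible, and the total weight changes only through the edges of the cutset between the chosen beads and the other bound beads. In \cite{GKRS} the shift is discrete, and the proof ends with a sum over approximations to cutsets. Here it is continuous, and we end by comparison with the lattice XY model. The only coarse-graining needed is a division of space into blocks.

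\subsection{Skeletons}

In an admissible configuration the wells are disjoint, and each contains at most one bead. An anchor with an empty well is {\em bare}. An anchor together with its bound bead is a {\em molecule}, which we regard as located at the anchor.

The {\em skeleton} $S$ of the configuration records the locations of the bare anchors, the molecules and the free beads, together with the types of all beads. To recover the configuration we need, in addition, the colors of the free beads and the {\em offset} $u\in(-1/2,1/2)^d$ of each bound bead from its anchor.

Say that a skeleton is {\em legal} if it satisfies the following conditions.
\begin{enumerate}
\item[(S1)] Its points are pairwise more than $r$ apart.
\item[(S2)] The distance between two anchors differs from each element of $T$ by more than $2$. The distance between an anchor and a free bead differs from each element of $T$ by more than $1$.
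\item[(S3)] Two of its points that carry beads of the same type are more than $17r$ apart.
\end{enumerate}

\begin{lemma} \label{lem-moat}
The skeleton of an admissible configuration is legal. Conversely, a legal skeleton with arbitrary offsets and colors gives an admissible configuration. In that configuration, two beads of which at least one is bound are at distance less than $8r-1/2$ if their skeleton points are within $8r$, and at distance more than $8r+1/2$ otherwise.
\end{lemma}

\noindent {\em Proof}: Conditions (S1) and (S2) restate (R1), the rule (R2) for free beads, and the first part of (R3) for free beads. Suppose that they hold.

Replacing one anchor by its bound bead changes a distance by less than $1/2$, and replacing two changes it by less than $1$. So the distance from a bound bead to any particle outside its molecule lies on the same side of each element of $T$ as the corresponding distance in the skeleton. It differs from each element of $T$ by more than $3/2$ if the other particle is an anchor, and by more than $1/2$ if it is a bead.

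Hence (R2) and the first part of (R3) hold automatically for bound beads, and the second part of (R3) is equivalent to (S3). The last assertion of the lemma is the comparison with $8r\in T$. \qed

\medskip

The decomposition into bare anchors, molecules and free beads is unique, and passing from the position of a bead to its offset has Jacobian $1$. We may therefore describe $\mu_L$ as follows. Take independent Poisson processes of three kinds of {\em objects}:
\begin{itemize}
\item bare anchors, with intensity $\za\,dx$;
\item molecules of each type, with intensity $\za\zb\,dx\,du$;
\item free beads of each type and color, with intensity $\zb\,dy$.
\end{itemize}
Then $\mu_L$ has density proportional to the indicator that the skeleton is legal, multiplied by the product of the factors (\ref{eq-beadfactor}).

\subsection{The main lemmas for crystallization}

Let $G(S)$ be the graph on the molecules of $S$ in which two molecules are adjacent when their anchors are within distance $8r$. If the bead of molecule $j$ is at $y_j$, set $\theta^k_j=2\pi y_{j,k}$ modulo $2\pi$.

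\begin{lemma} \label{lem-shift}
Under $\mu_L$, conditionally on $S$, the families $\theta^1,\ldots,\theta^d$ are independent. Each is an XY model on $G(S)$ with all couplings equal to $\beta$.
\end{lemma}

Write $\langle\cdot\rangle_S$ for expectation in this XY model, and set
$$
M(S)=\sum_{j,j'}\langle\cos(\theta_j-\theta_{j'})\rangle_S,
$$
where $j$ and $j'$ run over the molecules located in $D_m$.

\begin{lemma} \label{lem-order}
Under the hypotheses of Theorem \ref{thm-finite}, $\E M(S)\geq K_L(m)/4$.
\end{lemma}

Both lemmas are proved in Section \ref{sec-lemmas}. To deduce Theorem \ref{thm-finite}, define $\tilde F_k$ in the same way as $F_k(D_m)$, except that a bound bead is counted exactly when its anchor lies in $D_m$. Both sums are $O(m^d)$ and they differ by $O(m^{d-1})$, with constants depending only on $d$. We have
$$
\tilde F_k=c_k(S)+\sum_j e^{i\theta^k_j},
$$
where $c_k(S)$ is the contribution of the anchors and free beads. Given $S$, the second term has mean zero, since the XY model is invariant under a common rotation of the angles. Therefore
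$$
\E\big(|\tilde F_k|^2\,\big|\,S\big)=|c_k(S)|^2+M(S)\geq M(S).
$$
Lemma \ref{lem-order} now gives (\ref{eq-one}). By conditional independence and Jensen's inequality,
$$
\E\prod_{k=1}^d|\tilde F_k|^2\geq\E\big(M(S)^d\big)\geq(K_L(m)/4)^d,
$$
which gives (\ref{eq-all}).

\section{Proof of Theorem \ref{thm-plane}} \label{sec-plane}

Let $d=2$. Consider the XY model with couplings $\beta/4$ on finite boxes increasing to $\Z^2$, with free boundary conditions. By monotonicity its two-point functions increase to a limit $\tau(a,b)$. Fr\"ohlich and Spencer \cite{FrohlichSpencer} proved that, given $\eta>0$, if $\beta$ is large enough then
$$
\tau(a,b)\geq c\,(1+|a-b|)^{-\eta}
$$
for some $c>0$. Fix such a $\beta$.

Every fixed box is a subgraph of $\Z_L^2$ once $L$ is large. So monotonicity gives $\liminf_L\tau_L(a,b)\geq\tau(a,b)$, and hence $\liminf_LK_L(m)\geq cm^{4-\eta}$. Let $\mu_\infty$ be the translation-invariant Gibbs measure constructed in Section \ref{sec-finitize}. By (\ref{eq-one}), under $\mu_\infty$,
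$$
\|F_1(D_m)\|\geq \tfrac12\, c^{1/2}\,m^{2-\eta/2}-Cm.
$$
Since $\eta<2$, the first term dominates. Changing the side of the square by less than $4r$ changes $F_1$ by $O(m)$, so a bound of the same order holds for squares of every large integer side. For such a square $F_1$ has mean zero, by translation invariance. The theorem follows.

\section{Proof of Lemmas \ref{lem-shift} and \ref{lem-order}} \label{sec-lemmas}

We begin with the recoloring.

\begin{claim} \label{claim-recolor}
Fix a legal skeleton $S$ and the offsets. The product of the factors (\ref{eq-beadfactor}), averaged over all colorings of the free beads, equals
\begin{equation} \label{eq-averaged}
c(S)\prod_{jj'\in E(G(S))}\ \prod_{k=1}^d w_+(y_{j,k}-y_{j',k}),
\end{equation}
where $c(S)>0$ depends only on $S$.
\end{claim}

\noindent {\em Proof}: Say that two beads {\em meet} if their distance is less than $8r+1/2$. Only pairs that meet have a factor different from $1$. Two beads that meet a common bead are within distance $16r+1$, so by (R3) they have different types.

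Suppose that a bead of color $\sigma$ meets a bead of type $t'$. Then it meets no other bead of type $t'$, and so the entry $\sigma(t',k)$ enters exactly one of the terms $h_{k,\eps_k}$ in the whole product. Now choose the colors of the free beads independently and uniformly. It follows that the signs $\eps_k$, over all $k$ and all meeting pairs that contain a free bead, are independent and uniform. After averaging, such a pair at displacement $x$ contributes
\begin{equation} \label{eq-mean}
\prod_{k=1}^d\frac{h_{k,+}(x)+h_{k,-}(x)}{2}.
\end{equation}

There are three cases. If both beads are free, then $x$ is determined by $S$, and so is (\ref{eq-mean}).

If exactly one is free, then by Lemma \ref{lem-moat} the skeleton determines whether they meet, and if they do then $|x|<8r-1/2$. In that case (\ref{eq-h}) and the identity $w_++w_-=2$ show that (\ref{eq-mean}) equals $\kappa^d$.

If both are bound, then both are white. By Lemma \ref{lem-moat} they meet exactly when their molecules are adjacent in $G(S)$, and then they contribute $\kappa^d\prod_kw_+(x_k)$. \qed

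\medskip

By Lemma \ref{lem-moat} and Claim \ref{claim-recolor}, the conditional density of the offsets given $S$ is proportional to (\ref{eq-averaged}) on the whole product of the wells. Reduction modulo $\Z^d$ carries Lebesgue measure on a well to uniform measure on $\R^d/\Z^d$. In terms of the angles, (\ref{eq-averaged}) is proportional to
$$
\prod_{k=1}^d\exp\Big\{\beta\sum_{jj'\in E(G(S))}\cos(\theta^k_j-\theta^k_{j'})\Big\}.
$$
This proves Lemma \ref{lem-shift}.

\medskip

We turn to Lemma \ref{lem-order}. Divide the torus into half-open cubes of side $4r$, called {\em blocks} and indexed by $\Z_L^d$. Let $\omega_a=1$ if a molecule is located in block $a$, and $\omega_a=0$ otherwise. Set
$$
p=\frac{e^{2d\beta}}{1+e^{2d\beta}}.
$$

\begin{claim} \label{claim-blocks}
Suppose that $\zb$ is large enough, and that $\za$ is large enough in terms of $\zb$, neither threshold depending on $L$. Then, conditionally on all objects located outside block $a$, the probability that $\omega_a=1$ is at least $p$.
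\end{claim}

\noindent {\em Proof}: Fix the objects outside the block, and normalize weights so that the empty filling of the block has weight $1$. A filling with no anchor consists of free beads. The total weight of all such fillings is at most
$$
A=\exp\{\zb\,N2^{dN}\,\Gamma_1(4r)^d\}.
$$

Next consider the fillings that consist of one bare anchor, placed in the cube of side $r$ at the center of the block. Such an anchor is at distance at least $3r/2>r+2$ from all other skeleton points. So the skeleton is legal unless the distance to one of those points is within $2$ of $8r$ or $17r$. Any such point is within $18r$ of the center of the block, and by (\ref{eq-count}) there are at most $N$ of them. The positions that one point rules out are covered by $4d$ slabs of thickness $4$. The excluded volume in the central cube is therefore at most
$$
16dNr^{d-1}=r^d/2.
$$
These fillings thus have total weight at least $\za r^d/2$. The conditional probability that the block contains no anchor is at most $2A/(\za r^d)$.

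Suppose now that the block contains an anchor. Take the lexicographically first one, and condition on everything except the content of its well. There are fewer than $N$ other skeleton points within distance $18r$ of it, so some type is carried by none of them. Turning the bare anchor into a molecule of that type keeps the skeleton legal. By Lemma \ref{lem-moat} every offset is allowed, and the well has volume $1$. So the well is empty with conditional probability at most $(1+\zb/\Gamma_1)^{-1}$.

Choose $\zb$, and then $\za$, so that each of these two probabilities is at most $(1-p)/2$. \qed

\medskip

For $\omega\in\{0,1\}^{\Z_L^d}$, let $\langle\cdot\rangle_\omega$ and $Z_\omega$ be the expectation and partition function of the XY model on $\Z_L^d$ with nearest-neighbor couplings $\beta\omega_u\omega_v$. Set
$$
f_{ab}(\omega)=\omega_a\omega_b\,\langle\cos(\theta_a-\theta_b)\rangle_\omega,
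$$
and let $\nu$ be the probability measure with $\nu(\omega)$ proportional to $Z_\omega$. The next claim is a case of Wells's inequality \cite{Wells}, in the form used in \cite{DarioGarban}. We include its short proof.

\begin{claim} \label{claim-wells}
For all $a$ and $b$, $\E_\nu f_{ab}\geq\tau_L(a,b)/4$.
\end{claim}

\noindent {\em Proof}: Take a second family of angles $\theta'$. Write $c_{uv}=\cos(\theta_u-\theta_v)$ and $c'_{uv}=\cos(\theta'_u-\theta'_v)$, and set
$$
\Delta^\pm_{uv}=\omega_u\omega_vc_{uv}\pm\tfrac14c'_{uv}.
$$
The difference $\E_\nu f_{ab}-\tau_L(a,b)/4$ is a positive multiple of
$$
\sum_\omega\int\!\!\int\Delta^-_{ab}\,\exp\Big\{\beta\sum_{uv}\Delta^+_{uv}\Big\}\,d\theta\,d\theta',
$$
where the sum in the exponent is over the edges of $\Z_L^d$. Two applications of the identity
$$
xy\pm x'y'=\tfrac12\big((x+x')(y\pm y')+(x-x')(y\mp y')\big)
$$
express each $\Delta^\pm_{uv}$ as a polynomial, with nonnegative coefficients, in $\omega_u\pm\frac12$, $\omega_v\pm\frac12$ and $c_{uv}\pm c'_{uv}$. Expand the exponential. Each resulting term is a nonnegative multiple of an integral of the form (\ref{eq-ginibre}) and of sums
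$$
\sum_{\omega_u\in\{0,1\}}\big(\omega_u+\tfrac12\big)^l\big(\omega_u-\tfrac12\big)^{l'}=2^{-l-l'}\big(3^l+(-1)^{l'}\big).
$$
All of these factors are nonnegative. \qed

\medskip

Given $S$, choose one molecule in each block with $\omega_a=1$. Points of adjacent blocks are less than $8r$ apart, so molecules chosen from adjacent blocks are adjacent in $G(S)$. By monotonicity we may delete all the other edges of $G(S)$ and discard all the other terms of $M(S)$. This gives
\begin{equation} \label{eq-compare}
M(S)\geq\sum_{a,b\in\{0,\ldots,m-1\}^d}f_{ab}(\omega).
\end{equation}
Monotonicity also shows that each $f_{ab}$ is an increasing function of $\omega$.

Changing one coordinate of $\omega$ from $0$ to $1$ multiplies $Z_\omega$ by at most $e^{2d\beta}$. So under $\nu$, each coordinate equals $1$ with conditional probability at most $p$, given the others. By Claim \ref{claim-blocks}, the corresponding probability under $\mu_L$ is at least $p$. Revealing the coordinates one at a time, we can couple the two laws so that the sample from $\mu_L$ dominates the sample from $\nu$. Now (\ref{eq-compare}) and Claim \ref{claim-wells} give
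$$
\E M(S)\geq\sum_{a,b\in\{0,\ldots,m-1\}^d}\E_\nu f_{ab}\geq K_L(m)/4,
$$
which is Lemma \ref{lem-order}.

\section{Proof of Theorem \ref{thm-hard} (hard constraints)} \label{sec-hard}

The only factors in our mixture other than $0$ and $1$ are those in (\ref{eq-beadfactor}). We will generate them by adding species that do not interact with each other, and then integrating these species out. This is the depletion mechanism of Asakura and Oosawa \cite{AsakuraOosawa}. The point to check is that it can produce (\ref{eq-h}) exactly.

Let $\alpha=\sqrt2-1$. The operator that sends $f$ to $\int_{-\alpha/2}^{\alpha/2}f(\cdot+u)\,du$ multiplies $e^{2\pi i l\xi}$ by $\sin(\pi\alpha l)/(\pi l)$ for $l\neq0$, and multiplies constants by $\alpha$. Since $\alpha$ is a quadratic irrational, $|\sin(\pi\alpha l)|\geq c/|l|$ for some $c>0$. The operator is therefore invertible on smooth $1$-periodic functions, and there are smooth even periodic functions $\tilde f_\pm$ with
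$$
\int_{-\alpha/2}^{\alpha/2}\tilde f_\eps(\xi+u)\,du=\tfrac12\log w_\eps(\xi).
$$
Choose $c_0>\max(\|\tilde f_+\|_\infty,\|\tilde f_-\|_\infty)$ and $\zeta>4c_0$, and set $f_\eps=(\tilde f_\eps+c_0)/\zeta$. Then $0<f_\eps<1/2$.

For each $k\in[d]$ fix an index $k'\neq k$, and define
\begin{eqnarray*}
P_{k,\eps} & = & \{y:\ |y|<1/2,\ 0<y_{k'}<f_\eps(y_k)\},\\
R_k & = & \{y:\ |y|<8r,\ {\rm dist}(y_k,\Z)<\alpha/2\}.
\end{eqnarray*}
Let $v_{k,\eps}(x)$ be the volume of $(x+P_{k,\eps})\cap R_k$. It is at most $1$, and it vanishes for $|x|\geq 8r+1/2$. For $|x|\leq 8r-1/2$ the set $x+P_{k,\eps}$ lies inside the cube $\{|y|<8r\}$, so
$$
\zeta\,v_{k,\eps}(x)=\zeta\int_{-\alpha/2}^{\alpha/2}f_\eps(u-x_k)\,du=\tfrac12\log w_\eps(x_k)+\alpha c_0.
$$
Hence the functions
\begin{equation} \label{eq-depletion}
h_{k,\eps}(x)=\exp\{\zeta v_{k,\eps}(x)+\zeta v_{k,\eps}(-x)\}
\end{equation}
are even and satisfy (\ref{eq-h}), with $\kappa=e^{2\alpha c_0}$ and $\Gamma=e^{2\zeta}$.

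The hard-core mixture has anchors and beads, subject to (R1)--(R3) but without the factors (\ref{eq-beadfactor}). It also has a species of {\em solvent} particles, of activity $\zeta$, for each quintuple $(t,t',k,\delta,\delta')$ with $t\neq t'$ in $[N]$, $k\in[d]$ and $\delta,\delta'\in\{\pm\}$. A particle of this species is forbidden in two kinds of region:
\begin{itemize}
\item in $y+P_{k,\delta\delta'}$, for each bead $(t,\sigma)$ at $y$ with $\sigma(t',k)=\delta$;
\item in $y'+R_k$, for each bead $(t',\sigma')$ at $y'$ with $\sigma'(t,k)=\delta'$.
\end{itemize}
Solvent particles have no other interactions.

On the torus, integrating out one solvent species multiplies the weight of the anchors and beads by a constant times $e^{-\zeta V}$, where $V$ is the volume forbidden to that species. Beads of the same type are more than $17r$ apart. So the regions of the first kind are pairwise disjoint, as are those of the second kind. Thus $V$ is the sum of the volumes of the regions, minus the volumes of the overlaps between a region of the first kind and one of the second.

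Summed over the solvent species, the regions around any one bead have total volume
$$
V_0=(N-1)\sum_{k=1}^d\big({\rm vol}(P_{k,+})+{\rm vol}(P_{k,-})+2\,{\rm vol}(R_k)\big),
$$
whatever its type and color. These terms only multiply the common activity of the beads by $e^{-\zeta V_0}$.

Now take beads $(t,\sigma)$ and $(t',\sigma')$ with $t\neq t'$, at displacement $x$, and fix $k$. Exactly two solvent species with index $k$ are excluded by both beads, one for each ordering of $t$ and $t'$. Their overlaps have volumes $v_{k,\eps_k}(x)$ and $v_{k,\eps_k}(-x)$, where $\eps_k=\sigma(t',k)\sigma'(t,k)$. The overlaps therefore produce precisely the factor (\ref{eq-beadfactor}), with $h_{k,\eps}$ given by (\ref{eq-depletion}).

Give the beads activity $e^{\zeta V_0}\zb$. Then the marginal law of the anchors and beads on the torus is $\mu_L$, and Theorem \ref{thm-finite} applies with $F_k$ counting anchors and beads only.

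The passage to infinite volume in Sections \ref{sec-finitize} and \ref{sec-plane} used three further facts: the range is finite, adding a particle multiplies the weight by a bounded factor, and the particles counted by $F_k$ have bounded number in a unit cube. All three hold for the hard-core mixture, so both arguments apply to it unchanged. This proves Theorem \ref{thm-hard}.

\end{document}
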